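\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\Xf}{X^{\boxplus}}
\newcommand{\Ro}{\mathring R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Free limit theorems for random matrices]{Free limit theorems for sums of independent random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

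\begin{abstract}
We compare a sum of independent Hermitian random matrices with the sum of free copies of the same summands. If products of two independent summands are small, then the two resolvents are close, and with high probability the random sum has no eigenvalues away from the spectrum of the free sum. A single summand may have the same order of magnitude as the whole sum, and neither invariance nor independence of entries is assumed. This carries the theory of intrinsic freeness from semicircular limits to infinitely divisible ones. As consequences we obtain a universal matrix form of the Bercovici--Pata bijection, matrix Bernstein and Chernoff bounds with the sharp free constants, and the Bai--Yin law for isotropic vectors in a thin shell whose one-dimensional marginals have a bounded moment of order greater than four.
\end{abstract}

\maketitle

\section{Introduction}

The limit theory for sums of free random variables runs parallel to the classical one. Bercovici and Pata \cite{BP} proved that classical and free convolution powers converge under the same conditions, to laws with the same L\'evy--Khintchine parameters. Chistyakov and G\"otze \cite{CG} established this for all infinitesimal triangular arrays by means of a system of subordination equations. They also gave Berry--Esseen bounds, which Maejima and Sakuma \cite{MS} have recently brought to the classical form. In these results the two sums converge together, but their limits differ.

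For matrix summands one can ask for more, namely that the classical sum and the free sum have \emph{the same} spectrum. Such statements are the reason why free limit laws occur in random matrix theory. They are known in two kinds of situations.

The first consists of models with a special structure. These include sums of rank one matrices whose vectors have concentrated quadratic forms \cite{MP,BY,BS,PP,CT}, unitarily invariant matrices \cite{HT,CM}, and the invariant ensembles by which Benaych-Georges \cite{BG} and Cabanal-Duvillard \cite{CD} realized the Bercovici--Pata bijection.

The second is the theory of intrinsic freeness of Bandeira, Boedihardjo and van Handel \cite{BBH}, together with the universality theorem of Brailovskaya and van Handel \cite{BH}. It applies to unstructured sums of independent $N\times N$ matrices and is the work closest to ours. It belongs, however, to the domain of the central limit theorem. Each summand has to be smaller than the standard deviation of the sum by a power of $\log N$, and the free model is semicircular. No L\'evy measure can appear.

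In this paper we prove a comparison theorem for unstructured sums in the infinitely divisible domain. We do not ask the summands to be small. We ask only that products of two independent summands be small, in the sense of Definition~\ref{inc}. Under this condition we compare the resolvents, with a bound free of the dimension, and we exclude eigenvalues away from the spectrum of the free sum. Gaussian and jump components are treated together.

The proof starts from the matrix version of the subordination system of \cite{CG}. It attaches to each summand a deterministic matrix function, and we replace these functions by the summands one at a time, in random order. The resolvent then evolves almost as a martingale. Over a short time its norm can at most double, and analyticity restores the original bound at the price of a very small shrinking of the spectral gap. Adding summands behind a moving barrier goes back to \cite{BSS,SV,CT}, and the compensation of the drift is a discrete form of the method of characteristics \cite{HL,SW}.

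Section~2 contains the statements. Section~3 collects facts on subordination and on matrix martingales. The resolvents are compared in Section~4 and the spectra in Section~5. In Section~6 we treat summands of low rank and derive the limit theorem and the bounds for extreme eigenvalues.

\section{Results}

We write $\|\cdot\|$ for the operator norm, $|\cdot|$ for the Euclidean norm, $\ip uv=u^*v$, and $\spec$ for the spectrum. Scalars are identified with multiples of the identity. The letter $c$ denotes positive absolute constants, which may change from place to place.

Let $A$ be a Hermitian $N\times N$ matrix, and let $Z_1,\dots,Z_n$ be independent Hermitian $N\times N$ random matrices such that
\begin{equation}\label{norm}
\E Z_k=0,\qquad \|Z_k\|\le1,\qquad \sum_{k=1}^n\E Z_k^2\le1 .
\end{equation}
Every sum of bounded independent Hermitian matrices is a multiple of a matrix of the form
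$$X=A+Z_1+\dots+Z_n .$$
Let $\rho_k$ be the law of $Z_k$. The measure $\rho=\rho_1+\dots+\rho_n$ on the Hermitian matrices plays the role of the L\'evy measure.

Let $(\mathcal M,\tau)$ be the free product of the algebras $L^\infty(\rho_k)$ with their expectations. The function $Y\mapsto Y$ is an element $\widehat Z_k$ of $M_N\otimes L^\infty(\rho_k)\subset M_N\otimes\mathcal M$. Its entries have the same joint law as those of $Z_k$, but the entries of different summands are now free instead of independent. Put
$$\Xf=A+\widehat Z_1+\dots+\widehat Z_n,\qquad G(z)=(\mathrm{id}\otimes\tau)\big[(z-\Xf)^{-1}\big]\in M_N .$$
For $N=1$ the laws of $X$ and $\Xf$ are the two convolutions compared in \cite{CG}.

\begin{definition}\label{inc}
Let $\ve>0$ and $0\le n\beta\le\ve^2$. A family satisfying \eqref{norm} is \emph{$(\ve,\beta)$-incoherent} if the following conditions hold for every matrix $U$ with $\|U\|\le1$. First, for all $Y\in\supp\rho$, all $k$ and all $u\in\C^N$,
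\begin{gather}
\P\{\|YUZ_k\|>\ve\}\le\beta,\label{I1}\\
\int|YUY'u|^2\,\rho(dY')\le\ve^2|u|^2 .\label{I2}
\end{gather}
Second, for all $g,h\in L^2(\rho;\C^N)$,
\begin{equation}\label{I3}
\Big|\iint\ip{g(Y')}{YUY'h(Y)}\,\rho(dY)\rho(dY')\Big|\le\ve\|g\|\|h\| .
\end{equation}
\end{definition}

Conditions \eqref{I1} and \eqref{I2} hold trivially if all $\|Z_k\|\le\ve$, but they also admit summands of norm one. Condition \eqref{I3} bounds the contribution of a crossing. It is related to the alignment parameter of Tropp \cite{Tr2}, which is used in \cite{BBH}.

The next two theorems are the main results of the paper.

\begin{theorem}\label{res}
Let $Z_1,\dots,Z_n$ be $(\ve,\beta)$-incoherent. For $0<\Im z\le1$ and all unit vectors $u,v$,
$$\E\big|\ip u{\big((z-X)^{-1}-G(z)\big)v}\big|^2\le c\,\ve\,(\Im z)^{-c}.$$
\end{theorem}

\begin{theorem}\label{sp}
There is an absolute constant $c_0$ with the following property. Let $0<\delta\le1$ and $p\ge2$, and let $Z_1,\dots,Z_n$ be $(\ve,\beta)$-incoherent with $\ve\le(\delta/p)^{c_0}$. Then
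$$\spec X\subset\spec\Xf+[-\delta,\delta]$$
outside an event of probability at most $\ve^{-2}(1+\|A\|)\,(nN^3e^{-p}+n^2\beta)$.
\end{theorem}

Thus, for bounded $\|A\|$, it is enough that $\ve$ be a sufficiently large negative power of $\log(nN)$ and that $n^2\beta=o(\ve^2)$. The factor $n^2$ counts the pairs of summands. We have not optimized $c_0$, and for small summands the exponents of \cite{BBH,BH} are better than ours. The reverse inclusion fails in general, because a value of $Z_k$ affects $\spec\Xf$ however small its probability is.

Condition \eqref{I3} cannot be omitted, as the scalars $Z_k=\pm n^{-1/2}$ show. Neither can \eqref{I1}. Indeed, take $n=N/2$ and $Z_k=\pm(e_ie_j^*+e_je_i^*)$, with a uniform sign and a uniform pair $i\ne j$. Then \eqref{I2} and \eqref{I3} hold with $\ve=cN^{-1/2}$, and $\|\Xf\|\le3$ for $A=0$. But $X$ is the signed adjacency matrix of a sparse random graph, whose norm tends to infinity.

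We now give a condition that is easy to verify. Let $W_1,\dots,W_n$ be independent Hermitian random matrices of rank at most $r$, and let $P_k$ be the projection onto the range of $W_k$. We call the family \emph{$(\theta,\beta)$-delocalized}, where $0<\theta\le1$ and $n\beta\le\theta^2$, if
\begin{equation}\label{deloc}
\P\{\|QP_k\|>\theta\}\le\beta\quad\text{for all $k$ and all projections $Q$ of rank at most $r$.}
\end{equation}
For $r=1$ this is a condition on one-dimensional marginals only.

\begin{proposition}\label{suff}
Let $(W_k,V_k)$, $1\le k\le n$, be independent pairs of Hermitian random matrices. Let the $W_k$ be $(\theta,\beta)$-delocalized of rank at most $r$, with $\|W_k\|\le1$ and $\sum\E W_k^2\le1$. Suppose that $\E V_k=0$, $\|V_k\|\le\theta$, $\sum\E V_k^2\le1$, and
\begin{equation}\label{v}
\sum_k\E|\Tr(V_kM)|^2\le\frac{\theta^2}{r+1}\Tr(M^*M),\qquad M\in M_N .
\end{equation}
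Then the matrices $Z_k=\frac13(W_k-\E W_k+V_k)$ are $(c\theta,\beta)$-incoherent.
\end{proposition}

The case $r=0$ is the regime of \cite{BBH,BH}. Our applications concern the opposite case $V_k=0$.

We recall the scalar limit theorem \cite[Theorems 2.1 and 2.2]{CG}. Let $\mu_{nk}$, $1\le k\le k_n$, be an infinitesimal array of probability measures on $\R$. Then $\delta_{-a_n}*\mu_{n1}*\dots*\mu_{nk_n}$ converges weakly to the infinitely divisible law with L\'evy--Khintchine pair $(\alpha,\nu)$ if and only if $\delta_{-a_n}\boxplus\mu_{n1}\boxplus\dots\boxplus\mu_{nk_n}$ converges weakly to the law $\mu^{\boxplus}_{\alpha,\nu}$ with Voiculescu transform
$$\alpha+\int\frac{1+xz}{z-x}\,\nu(dx).$$
In that case, if $\widehat\mu_{nk}$ is the shift of $\mu_{nk}$ by $-a_{nk}$, where $a_{nk}=\int_{|x|<1}x\,\mu_{nk}(dx)$, then
\begin{equation}\label{gned}
\sum_k\frac{x^2}{1+x^2}\,\widehat\mu_{nk}(dx)\to\nu\quad\text{weakly}.
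\end{equation}

A Hermitian random matrix $W$ is \emph{isotropic with law $\mu$} if $\E f(W)$ equals the scalar $\int f\,d\mu$ for every bounded Borel function $f$. This is much weaker than unitary invariance. For bounded isotropic summands with laws $\mu_k$, the spectrum of the free sum is the support of $\mu_1\boxplus\dots\boxplus\mu_n$; see Section~6. The next theorem requires no moments.

\begin{theorem}\label{lim}
For each $n$ let $W_{n1},\dots,W_{nk_n}$ be a $(\theta_n,\beta_n)$-delocalized family, where $\theta_n\to0$, and let $W_{nk}$ be isotropic with law $\mu_{nk}$. Suppose that $\delta_{-a_n}*\mu_{n1}*\dots*\mu_{nk_n}$ converges weakly to the infinitely divisible law with pair $(\alpha,\nu)$. Then the empirical eigenvalue distribution of $\sum_kW_{nk}-a_n$ converges weakly, in probability, to $\mu^{\boxplus}_{\alpha,\nu}$.
\end{theorem}

We turn to the extreme eigenvalues.

\begin{corollary}\label{edge}
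\textup{(a)} Under the assumptions of Theorem~\ref{sp}, and outside the same event,
$$\lambda_{\max}(X)\le\delta+\inf_F\lambda_{\max}\Big(A+F+\sum_k\E\,Z_k(F-Z_k)^{-1}Z_k\Big).$$
The infimum is over the matrices $F>0$ such that $F>Y$ for all $Y\in\supp\rho$. In particular, if $Z_k\le b$ for all $k$ and $\sum\E Z_k^2\le\sigma^2$, then $\lambda_{\max}(X)\le\lambda_{\max}(A)+2\sigma+b+\delta$.

\textup{(b)} Let $W_1,\dots,W_n$ be $(\theta,\beta)$-delocalized, with $0\le W_k\le1$ and $0\le m\le\sum\E W_k\le M$. Put $s=1+\sqrt M$. If $0<\delta\le1$, $p\ge2$ and $\theta\le(\delta/p)^c$, then
$$(\sqrt m-1)_+^2-\delta s\ \le\ \sum_kW_k\ \le\ (\sqrt M+1)^2+\delta s$$
outside an event of probability at most $\theta^{-2}s\,(nN^3e^{-p}+n^2\beta)$.
\end{corollary}

The bound in (a) is an analogue, with jumps, of Lehner's formula \cite{Le} for semicircular operators. The main terms in (a) and (b) contain no factor $\log N$, and they are the edges of the free Poisson law, so their constants cannot be improved. For summands of rank one, Marcus, Spielman and Srivastava \cite{MSS} showed that the bound $(\sqrt M+1)^2$ holds with positive probability. By (b), delocalization makes it typical.

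\begin{theorem}\label{by}
Let $N/n\to y\in(0,\infty)$. For each $n$ let $x_1,\dots,x_n$ be independent random vectors in $\C^N$ with $\E x_kx_k^*=1$. Suppose that $\max_k\big||x_k|^2/N-1\big|\to0$ in probability and that, for some $q>4$,
$$\sup_{n,k}\ \sup_{|u|=1}\E|\ip u{x_k}|^q<\infty .$$
Then the largest and the smallest eigenvalue of $n^{-1}\sum_kx_kx_k^*$ converge in probability to $(1+\sqrt y)^2$ and $(1-\sqrt y)_+^2$.
\end{theorem}

For independent identically distributed entries this is the Bai--Yin law \cite{BY}, for which the fourth moment is the threshold. Chafa\"{\i} and Tikhomirov \cite{CT} allowed dependent entries under tail conditions on the lengths of projections of the vectors. Under moment conditions like ours, Tikhomirov \cite{Ti} obtained the right order of magnitude, with unspecified constants.

Our results need no concentration of general quadratic forms. For example, let each $x_k$ be a tensor product of $d$ independent uniform unit vectors in $\C^2$, so that $N=2^d$. A quadratic form acting on one factor does not concentrate. However, $\E(x_kx_k^*)^{\otimes4}\le5^{-d}$, so \eqref{deloc} holds with $\beta=\theta^{-8}5^{-d}$. If $n$ is proportional to $N$, then Theorem~\ref{lim} and Corollary~\ref{edge}(b) give the Marchenko--Pastur law for $\sum x_kx_k^*$, together with the convergence of both edges. This model was studied in \cite{AHH} for factors of large dimension.

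\section{Auxiliary results}

In Sections~3--5 the family is $(\ve,\beta)$-incoherent. For a matrix $B$ let $\Im B=(B-B^*)/2i$. If $\Im B\ge\eta>0$ and $R=B^{-1}$, then
\begin{equation}\label{ward}
\|R\|\le\eta^{-1},\qquad -\Im R=R^*(\Im B)R=R(\Im B)R^* .
\end{equation}

Put $s_k=\E Z_k^2$, and let $(Z_k')$ be an independent copy of $(Z_k)$. If $u$ is a unit eigenvector for the largest eigenvalue of $s_k$, then \eqref{I1} gives
$$\|s_k\|^2=\E\ip{Z_ku}{(Z_kZ_k')Z_k'u}\le\ve\|s_k\|+\ve^2 .$$
Hence the summands are infinitesimal in the sense that
\begin{equation}\label{sk}
\|s_k\|\le2\ve .
\end{equation}
We write $M=O_k(a)$ if $|\ip u{Mv}|\le a|s_k^{1/2}u||s_k^{1/2}v|$ for all $u,v$. For example, $\E Z_kMZ_k=O_k(a)$ for every random $M$ with $\|M\|\le a$. By \eqref{norm}, \eqref{sk} and the Cauchy--Schwarz inequality, for every set $I$ of indices,
\begin{equation}\label{Ok}
\Big\|\sum_{k\in I}O_k(a)\Big\|\le a,\qquad |O_k(a)v|\le a\sqrt{2\ve}\,|s_k^{1/2}v|,\qquad \|O_k(a)\|\le2\ve a .
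\end{equation}

For $\Im F>0$ and Hermitian $Y$ define
$$T(F,Y)=Y+Y(F-Y)^{-1}Y,\qquad \varphi_k(F)=\E\,T(F,Z_k)=\E\,Z_k(F-Z_k)^{-1}Z_k .$$
Put $\varphi_I=\sum_{k\in I}\varphi_k$ and $\rho_I=\sum_{k\in I}\rho_k$. The function $\varphi_I$ is a matrix form of the free L\'evy--Khintchine integral. Since $T(F,Y)=Y(1-F^{-1}Y)^{-1}=(1-YF^{-1})^{-1}Y$, we have
\begin{gather}
Y(F-Y)^{-1}=T(F,Y)F^{-1},\qquad (F-Y)^{-1}=F^{-1}+F^{-1}T(F,Y)F^{-1},\label{T1}\\
T(F_1,Y)-T(F_2,Y)=T(F_1,Y)(F_1^{-1}-F_2^{-1})T(F_2,Y).\label{T2}
\end{gather}
In \eqref{T2} the two outer factors may be interchanged.

\begin{lemma}\label{schur}
Let $(\mathcal A,\psi)$ be a tracial von Neumann algebra and $E=\mathrm{id}\otimes\psi$. Let $S\in M_N\otimes\mathcal A$ be selfadjoint with $ES=0$, and let $B\in M_N$ satisfy $\Im B\ge\eta>0$. Then $E[(B-S)^{-1}]=(B-C)^{-1}$, where $\Im C\le0$ and
$$|\ip u{Cv}|\le\eta^{-1}|(ES^2)^{1/2}u|\,|(ES^2)^{1/2}v| .$$
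\end{lemma}

\begin{proof}
Split $\C^N\otimes L^2(\mathcal A)$ into $\C^N\otimes1$ and its orthogonal complement. Then $S$ has diagonal blocks $0$ and $S'$, and a lower left block $V$ with $V^*V=ES^2$. The Schur complement formula gives $C=V^*(B\otimes1-S')^{-1}V$.
\end{proof}

Let $G_k(z)$ be the conditional expectation of $(z-\Xf)^{-1}$ onto $M_N\otimes L^\infty(\rho_k)$, regarded as a function of $Z_k$. It is analytic off $\spec\Xf$, it satisfies $\E G_k=G$, and $\|G_k(z)\|\le1/\dist(z,\spec\Xf)$. The algebras $M_N\otimes L^\infty(\rho_k)$ are free over $M_N$. We may therefore use the subordination theorem of Biane \cite{Bi} and Voiculescu \cite{Vo}, see also \cite{BMS}, in the following form.

\begin{proposition}\label{sub}
There are analytic functions $\omega_k:\C^+\to M_N$ such that $\Im\omega_k(z)\ge\Im z$ and $G_k(z)=(\omega_k(z)-Z_k)^{-1}$.
\end{proposition}

From now on $F(z)=G(z)^{-1}$ and $C_k(z)=\omega_k(z)-F(z)$. Equation \eqref{system} below is the matrix form of the system used in \cite{CG}.

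\begin{lemma}\label{Ck}
For $z\in\C^+$ we have $\Im C_k\le0$, $C_k=O_k(1/\Im z)$, and
\begin{equation}\label{system}
z-A=F+C_1+\dots+C_n .
\end{equation}
Let $0<\delta\le1$, $\ve\le\delta^2/8$ and $\Omega_\delta=\{z:\dist(z,\spec\Xf)>\delta\}$. Then $C_k$ extends analytically to $\Omega_\delta$, where $C_k(\bar z)=C_k(z)^*$ and $C_k=O_k(2/\delta)$. For $z\in\Omega_\delta\cap\C^+$,
\begin{equation}\label{CF}
\|(F-Z_k)^{-1}\|\le2/\delta\quad\text{a.s.},\qquad C_k-\varphi_k(F)=O_k(16\ve\delta^{-3}).
\end{equation}
\end{lemma}

\begin{proof}
The first two claims follow from Lemma~\ref{schur}, since $G=\E(\omega_k-Z_k)^{-1}$. Next,
$$(z-A)G-1=\sum_k\E Z_kG_k=\sum_k(\omega_kG-1)=\sum_kC_kG,$$
which is \eqref{system}.

In the lower half-plane put $\omega_k(z)=\omega_k(\bar z)^*$. On $\Omega_\delta$ consider the analytic functions $e_k=\E Z_kG_kZ_k=O_k(1/\delta)$ and $a_k=\E G_kZ_k$. We have $\|a_k\|\le\sqrt{2\ve}/\delta\le1/2$. For nonreal $z$ the identities
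$$G_k=\omega_k^{-1}+G_kZ_k\omega_k^{-1}=\omega_k^{-1}+\omega_k^{-1}Z_kG_k$$
give $G=(1+a_k)\omega_k^{-1}$ and $a_k=\omega_k^{-1}e_k$. Therefore
$$C_k=e_k(1+a_k)^{-1}=e_k-e_k(1+a_k)^{-2}Ge_k .$$
This formula provides the extension. It also shows that $C_k=e_k+O_k(8\ve\delta^{-3})=O_k(2/\delta)$, so that $\|C_k\|\le4\ve/\delta\le\delta/2$. Since $F-Z_k=G_k^{-1}-C_k$, we obtain $\|(F-Z_k)^{-1}\|\le2/\delta$ and $\|(F-Z_k)^{-1}-G_k\|\le8\ve\delta^{-3}$. This yields \eqref{CF}.
\end{proof}

The next lemma is proved by weighting with imaginary parts, as is usual for the matrix Dyson equation; compare \cite{AEK}.

\begin{lemma}\label{stab}
For $j=1,2$ let $0<\eta\le\Im F_j\le m$, and suppose that $B_j=F_j+\varphi_I(F_j)$ satisfies $\Im B_j\ge\eta/2$. Then
$$\|F_1^{-1}-F_2^{-1}\|\le2m^2\eta^{-4}\|B_1-B_2\| .$$
\end{lemma}

\begin{proof}
Put $S_j=\Im F_j$ and $L_j=(F_j-Y)^{-1}$. Then
$$F_1-F_2=B_1-B_2+\int YL_1(F_1-F_2)L_2Y\,\rho_I(dY).$$
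By \eqref{ward},
$$\int YL_jS_jL_j^*Y\,d\rho_I=\int YL_j^*S_jL_jY\,d\rho_I=S_j-\Im B_j\le\Big(1-\frac\eta{2m}\Big)S_j .$$
By the Cauchy--Schwarz inequality, $t=\|S_1^{-1/2}(F_1-F_2)S_2^{-1/2}\|$ therefore satisfies
$$t\le\eta^{-1}\|B_1-B_2\|+\Big(1-\frac\eta{2m}\Big)t .$$
It remains to note that $\|F_1^{-1}-F_2^{-1}\|\le\eta^{-2}mt$.
\end{proof}

We use the matrix Freedman inequality \cite[Corollary 1.3]{Tr1} in the following form.

\begin{proposition}\label{freed}
Let $d_j$ be martingale differences with values in the $N_1\times N_2$ matrices, and let $\|d_j\|\le a$. Suppose that the sums of the conditional expectations, given the past, of $d_j^*d_j$ and of $d_jd_j^*$ both have norm at most $v^2$. Then, for $p>0$,
$$\P\Big\{\max_l\Big\|\sum_{j\le l}d_j\Big\|>2v\sqrt p+2ap\Big\}\le(N_1+N_2)e^{-p}.$$
\end{proposition}

Revealing the variables in random order turns variance bounds into tail bounds. Below, the variance of a random vector $w$ is $\E|w-\E w|^2$, and $Z_J=(Z_k)_{k\in J}$.

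\begin{lemma}\label{conc}
Let $f$ be a bounded function of $Z_I$ with values in the $N_1\times N_2$ matrices. Suppose that for every $J\subset I$ and all unit vectors $u,v$ the conditional variances of $fu$ and $f^*v$ given $Z_J$ are at most $\gamma^2$. Suppose also that there are functions $f_k$, not depending on $Z_k$, with
$$\sum_{k\in I}\E(\|f-f_k\|-\gamma)_+\le\gamma\beta' .$$
Then, for $p\ge\max(2,\log n)$,
$$\P\{\|f-\E f\|>cp\gamma\}\le(N_1+N_2)e^{-p}+8\beta' .$$
\end{lemma}

\begin{proof}
Reveal the pairs $(k,Z_k)$ in an independent, uniformly random order, and let $d_j$ be the increments of the Doob martingale of $f$. Suppose that $Z_J$ has been revealed and $|J|=j$. The next increment is
$$g_k=\E[f\mid Z_{J\cup\{k\}}]-\E[f\mid Z_J],$$
with $k$ uniform in $I\setminus J$. Given $Z_J$, the vectors $g_ku$ are the projections of $(f-\E[f\mid Z_J])u$ onto mutually orthogonal subspaces of $L^2$. By Bessel's inequality, the conditional expectation of $|d_ju|^2$ is at most $\gamma^2/(|I|-j)$.The same holds for $d_j^*$. So both predictable variations are at most $(1+\log n)\gamma^2\le2p\gamma^2$.

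In the formula for $g_k$ we may replace $f$ by $f-f_k$. By Jensen's inequality,
$$\sum_j\E\|d_j\|1_{\{\|d_j\|>4\gamma\}}\le2\sum_j\E(\|d_j\|-2\gamma)_+\le4\gamma\beta' .$$
Split $d_j$ into $d_j1_{\{\|d_j\|\le4\gamma\}}$ and $d_j1_{\{\|d_j\|>4\gamma\}}$, and center both parts conditionally. Proposition~\ref{freed} applies to the first parts with $a=8\gamma$. The sum of the second parts has expected norm at most $8\gamma\beta'$, and Markov's inequality finishes the proof.
\end{proof}

\section{Resolvents of classical and free sums}

In this section we prove Theorem~\ref{res}, together with the estimates for partial sums that are needed in Section~5.

Fix $0<\eta\le1$. We write $a\prec b$ if $a\le c\eta^{-c}b$. We assume that $\ve\le\eta^2/32$, since otherwise Theorem~\ref{res} is trivial for $\Im z=\eta$.

Let $\mathcal H=L^2(\rho;\C^N)$, on which matrices act pointwise. Define $\xi:\C^N\to\mathcal H$ and $\Lambda:\mathcal H\to\mathcal H$ by
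$$(\xi u)(Y)=Yu,\qquad (\Lambda h)(Y)=Yh(Y),$$
so that $\xi^*h=\int Yh(Y)\,\rho(dY)$. Both maps are contractions by \eqref{norm}. So is multiplication by $\chi_I=d\rho_I/d\rho$.

Fix a set $I\subset\{1,\dots,n\}$ and a matrix $B$ with $\Im B\ge\eta$. Put
$$H=B-\sum_{k\in I}Z_k,\qquad R=H^{-1},\qquad \Ro=R-\E R .$$
For $k\in I$ put $H_k=H+Z_k$ and $R_k=H_k^{-1}$. These two matrices do not depend on $Z_k$, and
\begin{equation}\label{loo}
R-R_k=RZ_kR_k=R_kZ_kR=R_kZ_kR_k+R_kZ_kRZ_kR_k .
\end{equation}
In the next three lemmas all sums are over $k\in I$.

\begin{lemma}\label{sum}
For a nonrandom vector $h$ in $\C^N$ or in $\mathcal H$,
$$\sum_k\E\|Z_kR_kh\|^2\le4\,\E\|Rh\|^2,\qquad \sum_k\E\|s_k^{1/2}(R-R_k)h\|^2\prec\ve\,\E\|Rh\|^2 .$$
\end{lemma}

\begin{proof}
Call the two sums $\Sigma_1$ and $\Sigma_2$. By \eqref{loo} and \eqref{sk}, $\Sigma_2\le2\ve\eta^{-2}\Sigma_1$. By independence,
$$\Sigma_1=\sum_k\E\|s_k^{1/2}R_kh\|^2\le2\,\E\|Rh\|^2+2\Sigma_2\le2\,\E\|Rh\|^2+\tfrac12\Sigma_1 .\qedhere$$
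\end{proof}

\begin{lemma}\label{var}
For $Y\in\supp\rho$ and unit vectors $u,v\in\C^N$, $h\in\mathcal H$,
$$\E|Y\Ro v|^2+\E|\xi^*\Ro h|^2+\E|\ip u{\Ro v}|^2\prec\ve .$$
The same holds with $\Ro^*$ in place of $\Ro$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be one of the contractions $Y$, $\xi^*$, $u^*$, and let $h$ denote a unit vector in its domain. We first check that, for $\|U\|\le1$,
\begin{equation}\label{Gam}
\int|\Gamma UY'h|^2\rho(dY')\le\ve,\qquad \P\{\|\Gamma UZ_k\|^2>\ve\}\le\beta .
\end{equation}
For $\Gamma=Y$ this follows from \eqref{I2} and \eqref{I1}. For $\Gamma=\xi^*$ the first bound follows from \eqref{I3} by duality, and $\|\xi^*UZ_k\|=\|Z_kU^*\xi\|\le\ve$ by \eqref{I2}.

Let $\Gamma=u^*$. It suffices to take $U=1$ and $h=v$. Apply \eqref{I3} to the contraction $vu^*$ and the functions $Y'\mapsto\ip u{Y'v}u$ and $Y\mapsto\overline{\ip u{Yv}}v$. For $t=\int|\ip u{Yv}|^2d\rho$ this gives $t^2\le\ve t$, which is the first bound. The second is trivial if all $Y\in\supp\rho$ have norm at most $\sqrt\ve$. Otherwise choose $Y\in\supp\rho$ and a unit vector $w$ with $|Yw|>\sqrt\ve$, and apply \eqref{I1} to the contraction $wu^*$. This proves \eqref{Gam}.

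By the Efron--Stein inequality and \eqref{loo},
$$\E|\Gamma\Ro h|^2\le2\sum_k\E|\Gamma R_kZ_kR_kh|^2+2\sum_k\E|\Gamma R_kZ_kRZ_kR_kh|^2 .$$
Apply \eqref{Gam} conditionally, with $U=\eta R_k$. By Lemma~\ref{sum}, the second sum is at most
$$\ve\eta^{-4}\sum_k\E\|Z_kR_kh\|^2+n\beta\eta^{-6}\prec\ve .$$

In the first sum we may replace $Z_k$ by $Z_k'$. Let $\E_k$ denote integration over $Z_k$. By \eqref{loo} and \eqref{sk}, $\|\E_kR-R_k\|\le2\ve\eta^{-3}$. Replace the left factor $R_k$ by $\E_kR$, and then by $R$ using Jensen's inequality. After that, replace the right factor $R_k$ by $R$. We obtain
$$\E|\Gamma R_kZ_k'R_kh|^2\prec\E|\Gamma RZ_k'Rh|^2+\E\|s_k^{1/2}(R-R_k)h\|^2+\ve^2\E\|Z_kR_kh\|^2 .$$
The matrix $R$ is the same for all $k$ and is independent of $(Z_k')$. So the first terms have sum $\prec\ve$ by \eqref{Gam}. The other terms have sum $\prec\ve$ by Lemma~\ref{sum}.

The resolvents entered only through \eqref{loo} and the bounds $\|R\|,\|R_k\|\le1/\eta$. Hence the proof applies to $R^*$ as well.
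\end{proof}

\begin{lemma}\label{mean}
Suppose that $\eta\le\Im B\le2/\eta$, and let $\bar F=(\E R)^{-1}$. Then $\eta\le\Im\bar F\le3/\eta$ and
$$\|\bar F+\varphi_I(\bar F)-B\|\prec\sqrt\ve .$$
\end{lemma}

\begin{proof}
The bounds on $\Im\bar F$ follow from Lemma~\ref{schur}. Let $u,v$ be unit vectors and $h=\bar Fv$. Then $\E Rh=v$, and by \eqref{ward}
$$\E|Rh|^2\le-\eta^{-1}\ip h{(\Im\E R)h}=\eta^{-1}\ip v{(\Im\bar F)v}\prec1 .$$
From $BR-1=\sum Z_kR$ and \eqref{T1} we get $(B-\bar F)v=\sum\E\,\varphi_k(H_k)R_kh$. Consequently $\ip u{(B-\bar F-\varphi_I(\bar F))v}=\Delta_1+\Delta_2+\Delta_3$, where
\begin{align*}
\Delta_1&=\sum_k\E\ip u{\varphi_k(H_k)(R_k-R)h},\\
\Delta_2&=\sum_k\E\ip u{(\varphi_k(H_k)-\varphi_k(H))Rh},\\
\Delta_3&=\E\ip u{(\varphi_I(H)-\varphi_I(\bar F))Rh}.
\end{align*}

Since $\varphi_k(H_k)=O_k(1/\eta)$, Lemma~\ref{sum} gives $|\Delta_1|\prec\sqrt\ve$.

Put $L_k=(H_k-Z_k')^{-1}$. Then $\varphi_k(H)-\varphi_k(H_k)$ is the expectation over $Z_k'$ of the matrix $Z_k'L_kZ_k(H-Z_k')^{-1}Z_k'$. Thus
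$$|\Delta_2|^2\le\eta^{-2}\sum_k\E|Z_kL_k^*Z_k'u|^2\ \sum_k\E|Z_k'Rh|^2\prec\ve .$$
Here we integrated first over $Z_k$, which is independent of $L_k^*Z_k'u$, and used \eqref{sk}.

Finally put $g(Y)=\chi_I(Y)T(\bar F,Y)^*u$. This is a nonrandom element of $\mathcal H$ with $\|g\|\le2/\eta$. By \eqref{T2},
\begin{align*}
\Delta_3&=\E\int\ip{\Ro^*g(Y)}{T(H,Y)Rh}\,\rho(dY)\\
&=\E\ip{\xi^*\Ro^*g}{Rh}+\E\int\ip{Y\Ro^*g(Y)}{(H-Y)^{-1}YRh}\,\rho(dY).
\end{align*}
Lemma~\ref{var} and the Cauchy--Schwarz inequality give $|\Delta_3|\prec\sqrt\ve$.
\end{proof}

We now interpolate between the free and the classical sum. For $I\subset\{1,\dots,n\}$ define
\begin{equation}\label{HI}
H_I(z)=z-A-\sum_{k\notin I}C_k(z)-\sum_{k\in I}Z_k,\qquad R_I(z)=H_I(z)^{-1}.
\end{equation}
By Lemma~\ref{Ck}, $\Im H_I(z)\ge\Im z$ and $R_\emptyset=G$. For the full set of indices, $R_I(z)=(z-X)^{-1}$.

\begin{proposition}\label{local}
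Let $\Im z=\eta$ and $D=R_I(z)-G(z)$. Then $\|\E D\|\prec\sqrt\ve$. Moreover, let $p\ge\max(2,\log n)$ and $\gamma=cp\eta^{-c}\sqrt\ve$ with $c$ sufficiently large. Then
\begin{equation}\label{invis}
\|\xi^*\chi_{I^c}D\xi\|\le\gamma,\qquad \|\Lambda D\xi\|\le\gamma,\qquad \|\Lambda D^*\xi\|\le\gamma
\end{equation}
outside an event of probability at most $cN^3e^{-p}$. For each $Y\in\supp\rho$,
\begin{equation}\label{YDY}
\P\{\|YDY\|>\gamma\}\le2Ne^{-p}+8n\beta\ve^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Take $B=z-A-\sum_{k\notin I}C_k=F+\sum_{k\in I}C_k$, so that $R=R_I(z)$. By Lemma~\ref{Ck}, $\Im B$ and $\Im F$ lie between $\eta$ and $2/\eta$. By \eqref{CF} with $\delta=\eta/2$, we have $\|F+\varphi_I(F)-B\|\prec\ve$. If this error and the error in Lemma~\ref{mean} are at most $\eta/2$, then Lemma~\ref{stab} gives $\|\E D\|\prec\sqrt\ve$. Otherwise $1\prec\sqrt\ve$, and the bound follows from $\|D\|\le2/\eta$.

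It remains to apply Lemma~\ref{conc}, with the parameter $c\eta^{-c}\sqrt\ve$, to the four functions
$$\xi^*\chi_{I^c}R\xi,\qquad \Lambda R\xi,\qquad \Lambda R^*\xi,\qquad YRY .$$
We define $f_k$ by replacing $R$ with $R_k$. The vectors $\Lambda M\xi u$, with $M\in M_N$ and $u\in\C^N$, span a space of dimension at most $N^3$. So all four functions may be regarded as matrices of size at most $N^3\times N$.

Conditioning on $Z_J$ changes $B$ by a Hermitian matrix and replaces $I$ by $I\setminus J$. Hence Lemma~\ref{var} supplies all the conditional variances. For instance,
$$\E\|\Lambda\Ro\xi u\|^2=\int\E|Y\Ro Yu|^2\rho(dY)\prec\ve|u|^2,\qquad \E|\xi^*\Ro^*\Lambda h|^2\prec\ve\|h\|^2 .$$

For the first three functions, \eqref{loo} and \eqref{I2} give $\|f-f_k\|\le\ve\eta^{-2}$, so we can take $\beta'=0$. For the fourth, $\|f-f_k\|\le\eta^{-2}$ always, and by \eqref{I1} the norm exceeds $\ve\eta^{-2}$ with probability at most $\beta$. So we can take $\beta'=n\beta\ve^{-1/2}$.
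\end{proof}

\begin{proof}[Proof of Theorem~\ref{res}]
Take $I=\{1,\dots,n\}$, and combine the bound on $\|\E D\|$ in Proposition~\ref{local} with the bound on $\E|\ip u{\Ro v}|^2$ in Lemma~\ref{var}.
\end{proof}

\section{Absence of eigenvalues outside the free spectrum}

In this section we prove Theorem~\ref{sp}. It suffices to obtain the inclusion with $5\delta$ in place of $\delta$, because $c_0$ may be increased. We may assume that $p\ge\log n$, since otherwise the bound on the probability exceeds one. Put
\begin{equation}\label{par}
\kappa=\frac{\delta^4}{10^4p},\qquad K=\frac{10p}{\delta\kappa},\qquad \eta=\frac{\delta^2}{20K}.
\end{equation}
Then $p/\delta\le1/\eta\le(p/\delta)^c$. In particular the number $\gamma$ of Proposition~\ref{local} satisfies $\gamma\prec\sqrt\ve$. We take $c_0$ so large that $\ve\le\eta^2/32$ and that each of the finitely many quantities $c\eta^{-c}\sqrt\ve$ arising below is at most $1/10$.

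We first study the effect of one more summand. Fix $z\in\Omega_\delta$ with $\Im z=\eta$. Fix a set $I$ and values of $Z_I$ for which \eqref{invis} holds. Write $H=H_I(z)$, $R=R_I(z)$ and $D=R-G$. Call $Y$ \emph{good} if $\|YDY\|\le\gamma$, and put
$$b=\rho_{I^c}\{Y:\ Y\text{ is not good}\}.$$
For $k\notin I$ let $d_k=R_{I\cup\{k\}}(z)-R$, and let $1_k$ be the indicator that $Z_k$ is good. In the following lemma, sums are over $k\notin I$ and expectations are over $Z_k$.

\begin{lemma}\label{step}
We have $\|d_k\|1_k\le4\delta^{-3}$ a.s., and
$$\Big\|\sum_k\E\,d_k1_k\Big\|\prec\sqrt\ve+b .$$
For every unit vector $u$,
\begin{equation}\label{qv}
\sum_k\E|d_ku|^2\le27\delta^{-4}\|R\|^2+c\eta^{-c}(\sqrt\ve+b),
\end{equation}
and the same bound holds for $d_k^*$.
\end{lemma}

The point of \eqref{qv} is that it contains $\|R\|^2$, whereas a direct estimate would give $\|R\|^4$.

\begin{proof}
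Put $T_k=T(F,Z_k)$, $R^+=(H-Z_k)^{-1}$ and $R'=(H-Z_k+C_k)^{-1}=R_{I\cup\{k\}}(z)$. All these resolvents have norm at most $1/\eta$. By \eqref{T1} and \eqref{T2},
\begin{equation}\label{dk}
d_k=RT_kR+R\,\big(T(H,Z_k)DT_k\big)\,R-R^+C_kR' .
\end{equation}

\emph{The middle term.} Consider any function of the form
$$\Theta(Y)=(1+YM_1(Y))\,YDY\,(1+M_2(Y)Y),\qquad \|M_1\|,\|M_2\|\le1/\eta .$$
Then $\|\Theta(Y)\|\prec\sqrt\ve$ for good $Y$. We claim that
\begin{equation}\label{Theta}
\Big\|\int\Theta\,d\rho_{I^c}\Big\|+\int\big(|\Theta u|^2+|\Theta^*u|^2\big)\,d\rho_{I^c}\prec\sqrt\ve+b .
\end{equation}
Expand $\Theta$ into four terms. The integral of $YDY$ is $\xi^*\chi_{I^c}D\xi$. The integrals of the two terms containing one $M_i$ have norm at most $\gamma/\eta$, by the Cauchy--Schwarz inequality and the last two bounds in \eqref{invis}. The fourth term, tested against unit vectors $u,v$, is at most $\gamma\eta^{-2}|Yu||Yv|$ for good $Y$ and is $\prec1$ for all $Y$. This bounds the first integral in \eqref{Theta}. For the second, use $|\Theta u|\prec|YDYu|+\|YDY\||Yu|$ and its analogue for $\Theta^*$.

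The matrices $T(H,Z_k)DT_k$, $T_k^*DT_k$ and $T_kDT_k^*$ are all of the form $\Theta(Z_k)$.

\emph{The last term.} We have $R'-R=R'(Z_k-C_k)R$ and $R^+-R=RZ_kR^+$. Also $C_k=O_k(1/\eta)$. So \eqref{sk} and \eqref{Ok} give
$$\sum_k\E|s_k^{1/2}(R'-R)u|^2+\sum_k\E|s_k^{1/2}(R^+-R)^*u|^2\prec\ve .$$
In particular $\sum\E|s_k^{1/2}R'u|^2+\sum\E|s_k^{1/2}(R^+)^*u|^2\prec1$. Write
$$R^+C_kR'-RC_kR=(R^+-R)C_kR'+RC_k(R'-R).$$
The Cauchy--Schwarz inequality and \eqref{Ok} now give
\begin{equation}\label{last}
\begin{gathered}
\Big\|\sum_k\E(R^+C_kR'-RC_kR)\Big\|\prec\sqrt\ve,\qquad \|R^+C_kR'\|\prec\ve,\\
\sum_k\E\big(|R^+C_kR'u|^2+|(R^+C_kR')^*u|^2\big)\prec\ve .
\end{gathered}
\end{equation}

\emph{The mean.} By \eqref{CF}, $\sum_k(\E T_k-C_k)=\sum_k(\varphi_k(F)-C_k)$ has norm $\prec\ve$. Together with \eqref{dk}--\eqref{last}, this shows that $\|\sum\E d_k\|\prec\sqrt\ve+b$. Inserting the indicators $1_k$ changes the sum by at most $2b/\eta$.

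\emph{The first term.} Since $z\in\Omega_\delta$, we have $-\Im G\le\eta\delta^{-2}$. Hence \eqref{ward} gives
\begin{equation}\label{RR}
R^*R\le\delta^{-2}-\eta^{-1}\Im D,\qquad RR^*\le\delta^{-2}-\eta^{-1}\Im D .
\end{equation}
By \eqref{CF}, $|T_kv|$ and $|T_k^*v|$ are at most $3\delta^{-1}|Z_kv|$. Using \eqref{RR} and \eqref{Theta}, we get
\begin{align*}
\sum_k\E|RT_kRu|^2&\le\delta^{-2}\sum_k\E|T_kRu|^2+\eta^{-3}\Big\|\sum_k\E\,T_k^*DT_k\Big\|\\
&\le9\delta^{-4}\|R\|^2+c\eta^{-c}(\sqrt\ve+b).
\end{align*}
The adjoint is treated in the same way. With \eqref{dk}--\eqref{last} this proves \eqref{qv}.

If $Z_k$ is good, \eqref{RR} also gives
$$\|T_kR\|^2\le9\delta^{-4}+\eta^{-1}\|T_kDT_k^*\|,\qquad \|RT_kR\|^2\le\delta^{-2}\|T_kR\|^2+\eta^{-3}\|T_k^*DT_k\| .$$
So $\|RT_kR\|^2\le9\delta^{-6}+c\eta^{-c}\sqrt\ve$. The other two terms in \eqref{dk} have norm $\prec\sqrt\ve$. Hence $\|d_k\|\le4\delta^{-3}$.
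\end{proof}

Let $\pi$ be a uniformly random permutation of $\{1,\dots,n\}$, independent of the summands. Put $I_j=\{\pi(1),\dots,\pi(j)\}$, and let $\mathcal F_j$ be generated by $\pi(i)$ and $Z_{\pi(i)}$ for $i\le j$. For $0\le j<n$ we give the step from $I_j$ to $I_{j+1}$ the weight $w_j=1/(n-j)$. The total weight is at most $1+\log n\le2p$.

Divide the steps into consecutive blocks as follows. A block takes the first unused step, and then takes further steps as long as its weight stays at most $\kappa$. So each block is a single step or has weight at most $\kappa$. Two consecutive blocks have total weight greater than $\kappa$. The number $L$ of blocks therefore satisfies
\begin{equation}\label{L}
L\le n,\qquad L\le5p/\kappa=\delta K/2 .
\end{equation}
Let $0=j_0<j_1<\dots<j_L=n$ be the endpoints of the blocks.

\begin{lemma}\label{block}
Fix $z\in\Omega_\delta$ with $\Im z=\eta$, and write $R(j)=R_{I_j}(z)$. Outside an event of probability at most $c\ve^{-1}(nN^3e^{-p}+n^2\beta)$, we have for all $0\le a<L$
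\begin{equation}\label{double}
\|R(j_a)\|\le K\quad\Longrightarrow\quad\|R(j_{a+1})\|\le2K .
\end{equation}
\end{lemma}

\begin{proof}
Call step $j$ good if $Z_{\pi(j+1)}$ is good for $D=R(j)-G$. Let $b_j$ be the value of $b$ for $I=I_j$. Then $w_jb_j$ is the conditional probability, given $\mathcal F_j$, that step $j$ is not good. Conditioning instead on $\pi$ and $Z_{\pi(j+1)}$, we see from \eqref{YDY} that
$$\E\,w_jb_j\le2Ne^{-p}+8n\beta\ve^{-1/2}.$$
Let $\mathcal E$ be the event that \eqref{invis} holds for every $I_j$ with $j<n$, that all steps are good, and that $\sum_jw_jb_j\le\sqrt\ve$. By Proposition~\ref{local} and Markov's inequality,
$$\P(\mathcal E^c)\le c\ve^{-1}(nN^3e^{-p}+n^2\beta).$$
On $\mathcal E$, the implication \eqref{double} holds for blocks of one step, because $4\delta^{-3}\le K$.

Consider a block of weight at most $\kappa$. Let $\zeta$ be the first $j\in[j_a,j_{a+1})$ at which $\|R(j)\|>2K$, or \eqref{invis} fails for $I_j$, or $\sum_{i\le j}w_ib_i>\sqrt\ve$. If there is no such $j$, let $\zeta=j_{a+1}$. This is a stopping time. For $j_a\le j<j_{a+1}$ put
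$$\tilde d_j=\big(R(j+1)-R(j)\big)\,1_{\{j<\zeta\}}\,1_{\{\text{step $j$ is good}\}} .$$
Given $\mathcal F_j$, each remaining index is chosen with probability $w_j$. So Lemma~\ref{step} yields $\|\tilde d_j\|\le4\delta^{-3}$ and
$$\sum_j\big\|\E[\tilde d_j\mid\mathcal F_j]\big\|\le c\eta^{-c}\sum_{j_a\le j<\zeta}w_j(\sqrt\ve+b_j)\le1 .$$
It also shows that both predictable variations of the conditionally centered $\tilde d_j$ are at most $v^2=108\delta^{-4}K^2\kappa+1$. By Proposition~\ref{freed} and \eqref{par}, outside an event of probability $2Ne^{-p}$,
$$\Big\|\sum_j\tilde d_j\Big\|\le1+2v\sqrt p+16p\delta^{-3}\le\frac K4+19p\delta^{-3}\le K .$$
Suppose that this bound holds, that $\mathcal E$ occurs, and that $\|R(j_a)\|\le K$. Then $\sum_j\tilde d_j=R(\zeta)-R(j_a)$, so $\|R(\zeta)\|\le2K$. On $\mathcal E$ this forces $\zeta=j_{a+1}$, which proves \eqref{double}. A union bound over the blocks completes the proof.
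\end{proof}

\begin{proof}[Proof of Theorem~\ref{sp}]
Fix $x_0\in\R$ with $\dist(x_0,\spec\Xf)>4\delta$. Consider the nested intervals
$$J_a=\{x\in\R:\ |x-x_0|\le\delta-a/K\},\qquad 0\le a\le L .$$
Suppose that \eqref{double} holds for all $a$ at each point $z=x+i\eta$ with $x\in(x_0+\eta\mathbb Z)\cap J_0$. We claim that
\begin{equation}\label{ind}
H_{I_{j_a}}(x)\ \text{ is invertible for all }x\in J_a,\qquad 0\le a\le L .
\end{equation}

By Lemma~\ref{Ck}, each $H_I$ is analytic in a neighbourhood of the disc $|z-x_0|\le3\delta$ and is Hermitian at the real points of this disc. In the disc, $\|\sum_{k\notin I}C_k\|\le2/\delta$. Cauchy's estimate gives
\begin{equation}\label{lip}
\|H_I'(z)\|\le3\delta^{-2},\qquad |z-x_0|\le2\delta .
\end{equation}
The identity $H_\emptyset G=1$ extends to $J_0$ by continuity. So \eqref{ind} holds for $a=0$.

Assume \eqref{ind} for some $a<L$, and let $I=I_{j_a}$. The function $R_I$ is analytic in $\C^+$, $\Im R_I\le0$, and $iyR_I(iy)\to1$ as $y\to\infty$. By the Nevanlinna representation,
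$$R_I(z)=\int_\R\frac{m_I(dt)}{z-t},$$
where $m_I$ is a positive matrix-valued measure whose total mass is the identity. By assumption, $R_I$ extends continuously to $J_a$ with Hermitian values. The Stieltjes inversion formula shows that $m_I$ vanishes on the interior of $J_a$. Consequently
$$\|R_I(x+i\eta)\|\le K,\qquad x\in J_{a+1}.$$
Put $I'=I_{j_{a+1}}$. By \eqref{double}, $\|R_{I'}(x+i\eta)\|\le2K$ for the grid points $x$ of $J_{a+1}$. Every $x'\in J_{a+1}$ lies within $\eta$ of such a point. By \eqref{lip} and \eqref{par},
$$\|H_{I'}(x')-H_{I'}(x+i\eta)\|\le6\eta\delta^{-2}<\frac1{2K}.$$
Hence $H_{I'}(x')$ is invertible, and \eqref{ind} follows by induction.

For $a=L$ the matrix in \eqref{ind} is $x-X$. In view of \eqref{L}, $X$ has no eigenvalue within $\delta/2$ of $x_0$.

By Proposition~\ref{freed}, $\|X\|\le\|A\|+4p$ outside an event of probability $2Ne^{-p}$. Apply the preceding argument to all $x_0\in\delta\mathbb Z$ with $|x_0|\le\|A\|+4p+1$ and $\dist(x_0,\spec\Xf)>4\delta$. This excludes every eigenvalue at distance more than $5\delta$ from $\spec\Xf$. Lemma~\ref{block} has been used at no more than $c\eta^{-c}(1+\|A\|)$ points $z$. Since $c\eta^{-c}\le\ve^{-1/2}$, the stated bound on the probability follows.
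\end{proof}

\section{Summands of low rank, the limit theorem and extreme eigenvalues}

If a family is $(\theta,\beta)$-delocalized, then \eqref{deloc}, applied to projections of rank one, gives
\begin{equation}\label{EP}
\E P_k\le\theta^2+\beta\le2\theta^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{suff}]
The normalization \eqref{norm} is clear. Put $\widetilde W_k=W_k-\E W_k$. By \eqref{EP}, $\|\E W_k\|\le2\theta^2$. So every $Y\in\supp\rho$ is the sum of a contraction $Y_0$ of rank at most $r$ and a matrix of norm at most $\theta$. Given $U$, we have $Y_0U=Y_0UQ$ for a projection $Q$ of rank at most $r$. Hence $\|YUZ_k\|\le\|QP_k\|+2\theta$, which gives \eqref{I1}.

Let $S$ stand for either $\widetilde W$ or $V$. For every projection $Q$ of rank at most $r$,
\begin{equation}\label{QS}
\sum_l\E|QS_lu|^2\le2\theta^2|u|^2 .
\end{equation}
For $S=\widetilde W$ the sum is at most $\sum\E\|QP_l\|^2|W_lu|^2\le(\theta^2+n\beta)|u|^2$. For $S=V$ apply \eqref{v} to $M=ue^*$, where $e$ runs through an orthonormal basis of the range of $Q$. Condition \eqref{I2} follows from \eqref{QS} and the decomposition of $Y$.

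To prove \eqref{I3}, let primes denote an independent copy of all variables, and put $h_k=h(Z_k)$ and $g_l'=g(Z_l')$. We have to bound
$$\sum_{k,l}\E\ip{g_l'}{(\widetilde W_k+V_k)U(\widetilde W_l'+V_l')h_k}.$$
With $\tilde h_k=h_k-\E h_k$ we have
$$\sum_{k,l}\E\ip{g_l'}{\widetilde W_kUS_l'h_k}=\sum_{k,l}\E\ip{W_kg_l'}{P_kUS_l'\tilde h_k}.$$
By the Cauchy--Schwarz inequality and \eqref{QS}, applied conditionally on $(W_k,V_k)$, this is at most $\sqrt2\,\theta\|g\|\|h\|$ in modulus. The term containing $V_k$ and $\widetilde W_l'$ has the same form after complex conjugation.

The remaining term equals $\sum_{a,b,d,e}U_{bd}\,x_{abe}\,y_{ade}$, where
$$x_{abe}=\sum_k\E\,(V_k)_{ab}(h_k)_e,\qquad y_{ade}=\sum_l\E\,\overline{(g_l')_a}\,(V_l')_{de}.$$
By \eqref{v} and duality, the arrays $x$ and $y$ have Euclidean norms at most $\theta\|h\|$ and $\theta\|g\|$. So this term is at most $\theta^2\|g\|\|h\|$ in modulus.
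\end{proof}

Let $W_k$ be bounded and isotropic with laws $\mu_k$, and let $\widehat W_k$ be their free copies. If $\int f\,d\mu_k=0$, then $(\mathrm{id}\otimes\tau)f(\widehat W_k)=0$. By freeness over $M_N$, alternating products of such elements also have expectation zero. Thus the $\widehat W_k$ are free with respect to the faithful trace $N^{-1}\Tr\otimes\tau$. Their sum has the law $\mu_1\boxplus\dots\boxplus\mu_n$, and its spectrum is the support of this law.

\begin{proof}[Proof of Theorem~\ref{lim}]
By \eqref{EP}, $\mu_{nk}(\R\setminus\{0\})\le2\theta_n^2$, so the array is infinitesimal. By the scalar limit theorem recalled in Section~2, $\delta_{-a_n}\boxplus\mu_{n1}\boxplus\dots\boxplus\mu_{nk_n}\to\mu^{\boxplus}_{\alpha,\nu}$, and \eqref{gned} holds.

For $t\ge2$ let $W_{nk}^t=W_{nk}1_{[-t,t]}(W_{nk})$. These matrices are isotropic, with laws $\mu_{nk}^t$ say, and they are still $(\theta_n,\beta_n)$-delocalized. Put $\ell_n(t)=\sum_k\mu_{nk}\{|x|>t\}$. By \eqref{gned}, $\sup_n\ell_n(t)\to0$ as $t\to\infty$.

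Also by \eqref{gned}, the sums $\sum_k\int_{|x|\le t}(x-a_{nk})^2\mu_{nk}(dx)$ are bounded in $n$. For large $n$ each $\mu_{nk}$ has an atom of mass at least $1/2$ at zero, so $\sum_ka_{nk}^2$ is bounded too. Hence $\sum_k\E(W_{nk}^t)^2$ is bounded in $n$.

After division by a constant depending on $t$, Proposition~\ref{suff} and Theorem~\ref{res} apply to $\sum_kW_{nk}^t-a_n$. Take $u=v$ and average over an orthonormal basis. We find that the Cauchy transforms of the eigenvalue distribution of this matrix and of $\delta_{-a_n}\boxplus\mu_{n1}^t\boxplus\dots\boxplus\mu_{nk_n}^t$ differ by $o(1)$ in $L^2$, for each $z$ with $0<\Im z\le1$.

It remains to remove the truncation. By the rank inequality, it changes the eigenvalue distribution by at most $\ell_n(t)$ in expected Kolmogorov distance. It changes the free convolution by at most $\ell_n(t)$ as well, since the Kolmogorov distance is subadditive under $\boxplus$ \cite[Proposition 4.13]{BV}. Let $n\to\infty$ and then $t\to\infty$. The Cauchy transforms converge in probability to that of $\mu^{\boxplus}_{\alpha,\nu}$, which proves the theorem.
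\end{proof}

The next lemma adapts the easy half of Lehner's argument \cite{Le}.

\begin{lemma}\label{leh}
Let $W_1,\dots,W_n$ be bounded Hermitian random matrices. Let $F>0$ satisfy $F>Y$ for all $Y$ in the supports of their laws. Put $t_k=\E[W_k+W_k(F-W_k)^{-1}W_k]$, and suppose that $t_k\ge-a$ for all $k$, where $a\ge0$. Then
$$\sum_k\widehat W_k\le F+a+\sum_kt_k .$$
\end{lemma}

\begin{proof}
On the free product Hilbert space let $\Pi_k$ be the projection onto the span of the reduced words whose first letter comes from the $k$-th algebra. These projections are mutually orthogonal. The whole space, tensored with $\C^N$, is the space of square integrable functions of $W_k$ with values in $\C^N\otimes\operatorname{ran}(1-\Pi_k)$. In this picture $\widehat W_k$ is multiplication by $W_k$, and $1-\Pi_k$ is the expectation.

Write a vector as $u+g$, with $u$ constant and $\E g=0$. Completing the square gives the pointwise inequality
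$$\ip{u+g}{W_k(u+g)}-\ip g{Fg}\le\ip u{\big(W_k+W_k(F-W_k)^{-1}W_k\big)u}.$$
Taking expectations, we get
$$\widehat W_k\le t_k\otimes(1-\Pi_k)+F\otimes\Pi_k\le t_k\otimes1+(F+a)\otimes\Pi_k .$$
Now sum over $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{edge}]
Part (a) follows from Theorem~\ref{sp} and Lemma~\ref{leh}, where $a=0$ because the $Z_k$ are centered. For the last statement of (a) take $F=b+\sigma$.

For (b), apply Proposition~\ref{suff} to $W_k/s$ with $V_k=0$. Then apply Theorem~\ref{sp}, with $\delta/4$ in place of $\delta$, to $X=(3s)^{-1}\sum W_k$. Here $\|A\|\le s/3$, and we may take $\ve=c\theta$ with $c\ge2$. With the stated probability, the spectrum of $\sum W_k$ lies within $3s\delta/4$ of that of $\sum\widehat W_k$.

In Lemma~\ref{leh} take $F=1+\sqrt M$; we may assume that $M>0$. Then $0\le t_k\le F(F-1)^{-1}\E W_k$, so
$$\sum_k\widehat W_k\le F+\frac{FM}{F-1}=(\sqrt M+1)^2 .$$
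If $m>1$, apply the lemma to $-W_k$ with $F=\sqrt m-1$. Now $t_k=-\E\,FW_k(F+W_k)^{-1}$. Thus $t_k\le-F(F+1)^{-1}\E W_k$, and $t_k\ge-2\theta^2$ by \eqref{EP}. Hence
$$\sum_k\widehat W_k\ge\frac{Fm}{F+1}-F-2\theta^2=(\sqrt m-1)^2-2\theta^2 .$$
Since $2\theta^2\le\delta/4$, the claim follows. For $m\le1$ the lower bound is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{by}]
Choose $t_n\to0$ such that the events $\mathcal E_k=\{||x_k|^2/N-1|\le t_n\}$ hold simultaneously with probability tending to one. Put
$$W_k=\frac{x_kx_k^*}{(1+t_n)N}\,1_{\mathcal E_k}.$$
Then $0\le W_k\le1$ and $\E W_k\le1/N$. By H\"older's inequality and the moment assumption, $\|\sum\E W_k-1/y\|\to0$. It suffices to show that the extreme eigenvalues of $\sum W_k$ converge in probability to $(y^{-1/2}+1)^2$ and $(y^{-1/2}-1)_+^2$.

By Markov's inequality, \eqref{deloc} holds with $r=1$ and $\beta=O(\theta^{-q}N^{-q/2})$. Take $\theta=N^{-a}$, where $0<a(q+2)<q/2-2$. Then $\theta^{-2}n^2\beta\to0$. Apply Corollary~\ref{edge}(b) with $p=\log^2N$ and an arbitrary fixed $\delta$. It gives the upper bound for the largest eigenvalue and the lower bound for the smallest.

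For the opposite bounds we show that the eigenvalue distribution converges to the free Poisson law of rate $1/y$. The two limits above are the extreme points of the support of that law. Its reciprocal Cauchy transform $f=f(z)$ satisfies $\Im f\ge\Im z$ and
$$f+y^{-1}+y^{-1}(f-1)^{-1}=z .$$
Put $Z_k=W_k-\E W_k$ and $A=\sum\E W_k$. A fixed multiple of this family is $(c\theta,\beta)$-incoherent. The equations below are homogeneous, so we suppress the scaling. Fix $z$ with $0<\Im z\le1$. Since $\E W_k^2\le\E W_k\le1/N$, the Cauchy--Schwarz inequality and the resolvent identity give
$$\varphi_k(f)=\E\,W_k^2(f-W_k)^{-1}+O(N^{-3/2})=(f-1)^{-1}\E W_k+o(N^{-1})$$
in norm, uniformly in $k$. In the last step we used that the nonzero eigenvalue of $W_k$ is $1+O(t_n)$.

Thus $f+\sum\varphi_k(f)=z-A+o(1)$. By Lemma~\ref{Ck}, also $F+\sum\varphi_k(F)=z-A+o(1)$. Lemma~\ref{stab} gives $\|G(z)-1/f(z)\|\to0$, and Theorem~\ref{res} completes the proof.
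\end{proof}

\end{document}
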